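\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corl}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem*{theoagain}{Theorem~\ref{theo:list}}
\newtheorem*{propagain}{Proposition~\ref{prop:small}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\To}{\Rightarrow}

\title{Reed's conjecture for dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reed conjectured that every graph satisfies $\chi\le\lceil(\Delta+1+\omega)/2\rceil$. We prove this bound, with no error term, for all large dense graphs: for every $\epsilon>0$, it holds for all sufficiently large $n$-vertex graphs with $\Delta\ge\epsilon n$. In particular, the conjecture has at most finitely many counterexamples of any given independence number. When $\omega\ge\epsilon n$, we obtain the same bound for the list-chromatic number.
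\end{abstract}

\maketitle

\section{Introduction}

We write $\chi(G)$, $\Delta(G)$, and $\omega(G)$ for the chromatic number, the maximum degree, and the clique number of a finite simple graph $G$. If each vertex $x$ has a list $L(x)$ of colors, an \textbf{$L$-coloring} is a proper coloring in which every vertex gets a color from its list. The \textbf{list-chromatic number} $\chi_\ell(G)$ is the least $k$ such that an $L$-coloring exists whenever all lists have size $k$.

Greedy coloring uses at most $\Delta+1$ colors, and a basic problem is to decide how many of them can be saved. Bernshteyn and Lee \cite{BL} studied one way of saving colors within the greedy algorithm, measured by a parameter called \emph{weak degeneracy}. They showed that it yields Brooks's theorem and that it saves $\Omega(\sqrt\Delta)$ colors in graphs of girth at least $5$ or of bounded chromatic number. They also showed that it saves at most $\sqrt{2n}$ colors in a regular graph on $n$ vertices. Dense graphs therefore mark the limit of this method. The number of colors that can really be saved is believed to be much larger, namely half the gap between $\Delta+1$ and $\omega$:

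\begin{conj}[Reed \cite{Reed}]\label{conj:Reed}
Every graph $G$ satisfies $\chi(G)\le\lceil(\Delta(G)+1+\omega(G))/2\rceil$.
\end{conj}

The corresponding bound is known for the independence number \cite{Faj} and for the fractional chromatic number \cite[Chapter 21]{MR}. Reed \cite{Reed} proved that $\chi\le\lceil(1-c)(\Delta+1)+c\omega\rceil$ for some $c>0$. After improvements in \cite{BPP,DP}, Hurley, de Joannis de Verclos, and Kang \cite{HJK} reached $c=0.119$ for large $\Delta$. A recent preprint \cite{Pal} obtains a local inequality of this type for all graphs by exchange arguments.

The exact bound is known for claw-free graphs \cite{KR} and several other hereditary classes. For large $\Delta$, it is known when $\omega\ge(1-10^{-8})\Delta$ \cite{Reed} and when $\omega\le\Delta^{c}$ with $c<1/100$ \cite{DKPS}. Rabern verified it for $n$-vertex graphs with $\Delta\ge n-\sqrt{n+7}$ \cite{RabNote}, and for those with $\chi>(n+3-\alpha)/2$, where $\alpha$ is the independence number \cite{RabLonely}. Our main result covers every positive density:

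\begin{theo}\label{theo:main}
For every $\epsilon>0$, there is $n_0$ such that every graph $G$ with $n\ge n_0$ vertices and $\Delta(G)\ge\epsilon n$ satisfies
\[
\chi(G)\,\le\,\left\lceil\frac{\Delta(G)+1+\omega(G)}{2}\right\rceil.
\]
\end{theo}

The bound is attained in this range, including the rounding. For example, replacing each vertex of a $5$-cycle by a $t$-clique gives $\Delta=3t-1$, $\omega=2t$, and $\chi=\lceil5t/2\rceil$. Since $\Delta+1\ge n/\alpha$, we also obtain the following:

\begin{corl}
For every $a$, Conjecture~\ref{conj:Reed} holds for all but finitely many graphs of independence number at most $a$.
\end{corl}

Kelly and Postle \cite{KP} conjectured that Reed's bound holds for list coloring too. The central part of this paper proves their conjecture when the clique number is linear in the number of vertices:

\begin{theo}\label{theo:list}
For every integer $M\ge1$, there is $W_0$ such that if $W\ge W_0$ is an integer and $G$ is a graph with at most $MW$ vertices and $\omega(G)\le W$, then $\chi_\ell(G)\le\lceil(\Delta(G)+1+W)/2\rceil$.
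\end{theo}

Here is the idea. Given a partial coloring, draw an arc $x\to u$ if $u$ is the only neighbor of $x$ with its color. An uncolored $x$ can then take that color and leave $u$ uncolored instead. With $(\Delta+1+W)/2$ colors, a vertex that sees every color sends about $W$ arcs or more. If $u$ receives more than $W$ arcs, then two of its in-neighbors are nonadjacent, and they can replace $u$ together. These exchanges have a long history. The count behind them is that of \cite{Faj}, the arcs are the lonely edges of \cite{RabLonely}, and Kierstead and Kostochka \cite{KK} use the same two-for-one exchange in their proof of the Hajnal--Szemer\'edi theorem.

The difficulty is that the two counts almost agree, so an error of one arc per vertex is already too much. In \S\ref{sec:prelim} we identify the sets, called \emph{blocks}, in which an uncolored vertex can be trapped. In \S\ref{sec:count} we count the arcs of a block with total error $o(W)$, assuming that few arcs escape from it. In \S\ref{sec:sealed} we control the escaping arcs by uncoloring finitely many additional vertices, and in \S\ref{sec:large} we finish the proof of Theorem~\ref{theo:list}.

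The remaining case of Theorem~\ref{theo:main} is treated in \S\ref{sec:small}, using Theorem~\ref{theo:list} and the Ramsey--Tur\'an embedding method of Erd\H os, Hajnal, S\'os, and Szemer\'edi \cite{EHSS}:

\begin{prop}\label{prop:small}
For every $\epsilon>0$, there are $\delta>0$ and $n_0$ such that Conjecture~\ref{conj:Reed} holds for all graphs with $n\ge n_0$ vertices, $\Delta\ge\epsilon n$, and $\omega\le\delta n$.
\end{prop}

Theorem~\ref{theo:main} follows: if $\omega>\delta n$, apply Theorem~\ref{theo:list} with $W=\omega$ and $M=\lceil1/\delta\rceil$.

Our proofs use compactness and give no explicit value of $n_0$. They also use density in an essential way, and we do not prove Conjecture~\ref{conj:Reed} for graphs with $\Delta=o(n)$. A natural next step is to remove the restriction on the number of vertices from Theorem~\ref{theo:list}:

\begin{conj}
For every $\epsilon>0$, all graphs with sufficiently large $\Delta$ and $\omega\ge\epsilon\Delta$ satisfy $\chi_\ell\le\lceil(\Delta+1+\omega)/2\rceil$.
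\end{conj}

\section{Preliminary results}\label{sec:prelim}

\subsection{The limit graph}

Until the end of \S\ref{sec:large}, suppose that Theorem~\ref{theo:list} fails for some $M$. Then there are integers $W_n\to\infty$ and $\Delta_n\le MW_n$, and graphs $G_n$ with at most $MW_n$ vertices, maximum degree at most $\Delta_n$, and clique number at most $W_n$, which are not colorable from some lists $L_n$ of size $k_n=\lceil(\Delta_n+1+W_n)/2\rceil$. Passing to induced subgraphs, we may assume that $G_n-v$ is $L_n$-colorable for every $v$.

A \textbf{skew matching} is a family of pairs $(a_i,b_i)$ of distinct nonadjacent vertices such that $a_i$ is adjacent to $b_j$ whenever $i\ne j$. It is an induced matching in the bipartite double cover of the complement. The theorem of Ruzsa and Szemer\'edi \cite{RS} (see also \cite{KS}) says that an $N$-vertex graph which is a union of at most $N$ induced matchings has $o(N^2)$ edges. Hence, for fixed $\eta>0$, a maximal family of edge-disjoint skew matchings of size $\lceil\eta W_n\rceil$ has $o(W_n)$ members. Letting $\eta\to0$ slowly, we get a graph $T_n$ on $V(G_n)$ with $o(W_n^2)$ edges such that every skew matching that avoids $T_n$ has size $o(W_n)$. Among the partial $L_n$-colorings with exactly one uncolored vertex, choose one with the fewest monochromatic edges of $T_n$.

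Take ultraproducts along a nonprincipal ultrafilter. This gives objects $G$, $L$, $W$, $\Delta$, $k$, $T$ and a partial coloring $\phi_0$. Let $V=V(G)$. An ultraproduct $X$ of finite sets is called \textbf{internal}. Its size $|X|$ is a nonstandard integer, and finite counting arguments remain valid for internal objects. The word ``finite'' will always have its standard meaning. We write $x=o(W)$ if $|x|\le\eta W$ for every real $\eta>0$, and $x=O(W)$ if this holds for some real $\eta$.

Let $\mu$ be the Loeb measure that assigns to an internal set $X\subseteq V$ the standard part of $|X|/W$. Thus $\mu(V)\le M$. We use the analogous measures on powers of $V$ and on the set of colors in use. We need the following standard facts \cite{ES,Gol}.
\begin{itemize}
\item A measurable set differs from an internal set by a null set, and it has internal subsets of measure arbitrarily close to its own.
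\item Fubini's theorem holds.
\item \textbf{Saturation:} countably many internal conditions can be satisfied simultaneously if any finitely many of them can.
\end{itemize}
Note that $G$ has no internal $L$-coloring and that every measurable clique has measure at most $1$.

\subsection{States, arcs, and moves}

\begin{defn}[States and arcs]
A \textbf{state} is an internal partial $L$-coloring $\phi$ that differs from $\phi_0$ on $o(W)$ vertices and has finitely many uncolored vertices, called \textbf{holes}. Let $I_c$ be the class of color $c$. The neighbors of $x$ in $I_c$ are its \textbf{$c$-blockers}. We write $x\to u$, and call this an \textbf{arc}, if $\phi(u)\in L(x)$ and $u$ is the only $\phi(u)$-blocker of $x$. Let $A(u)=\{x:x\to u\}$ and $B(x)=\{u:x\to u\}$. For a measurable set $X$, put
\[
\inn_X(u)=\mu(A(u)\cap X),\qquad \out_X(x)=\mu(B(x)\cap X),\qquad d_X(x)=\mu(N(x)\cap X).
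\]
\end{defn}

The set $A(u)$ depends only on the class of $u$, and a change of state alters each $B(x)$ by a null set. Define
\[
e(x,c)=|N[x]\cap I_c|-2\cdot\mathbf 1_{c\in L(x)}\qquad\text{and}\qquad e_+=\max\{e,0\}.
\]
Then $e(x,c)=-1$ exactly when $c=\phi(x)$ or $x$ has an arc into $I_c$. If $e(x,c)=-2$, we say that $c$ is \textbf{free} at $x$. If $N[x]$ contains $h$ holes, then
\begin{equation}\label{eq:sum}
\sum_c e(x,c)\,=\,|N[x]|-h-2k\,\le\,-W-h.
\end{equation}

Almost all colors have finite classes, because at most $|V|/K$ classes have more than $K$ vertices. Call a measurable set $Y\subseteq V$ \textbf{spread} if every null set of colors covers only a null part of $Y$. The sets $B(x)$ are spread, as are countable unions of spread sets. So is $\{u:\inn_V(u)>0\}$, since the sets $A(u)$ with $u$ in a single class are disjoint. A non-null spread set has a non-null internal subset whose vertices have distinct colors. It also contains vertices with \textbf{fresh} colors, by which we mean colors that differ from each other and from the finitely many colors already under consideration.

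\begin{defn}[Moves]
A \textbf{move} replaces finitely many classes $I_c$ by independent sets $I'_c\subseteq\{x:c\in L(x)\}$ that differ from them in finitely many vertices. The new classes may overlap each other and the old ones. The colors involved form the \textbf{palette} of the move, and the move \textbf{avoids} every set disjoint from its palette. Its \textbf{effect} is $\sum_c(\mathbf 1_{I'_c}-\mathbf 1_{I_c})$, written as a formal sum of vertices.

For a colored vertex $u$, we write $p\To u$ if every finite set of colors not containing $\phi(u)$ is avoided by some move with effect $p-u$. A vertex $p$ is \textbf{stuck} if there is a finite set $F$ of colors such that no move avoiding $F$ has effect $p$. Such a set $F$ is a \textbf{barrier} for $p$.
\end{defn}

A move with effect $0$ produces another state. A move whose effect is a hole produces a state with fewer holes. Moves with disjoint palettes can be added. In particular, given relations $p_i\To u_i$ in which the $u_i$ have distinct colors, we can choose the corresponding moves one at a time so that their palettes are disjoint and avoid any finitely many other colors. We will do this without further comment, and will usually describe a move by writing its effect as a sum.

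Clearly $x\to u$ implies $x\To u$. If $F$ is a barrier for $p$, $p\To y$, and $\phi(y)\notin F$, then $y$ is stuck. A stuck vertex $y$ has finitely many free colors, so $\out_V(y)\ge1$ by \eqref{eq:sum}.

\begin{lemma}[Merging]\label{lemma:merge}
Let $F$ be a barrier for $p$. Suppose that $a,b\in A(u)$, that $p\To a$ and $u\To b$, and that $a$, $b$, $u$ have distinct colors outside $F$. Then $a$ and $b$ are adjacent.
\end{lemma}
\begin{proof}
Otherwise $a$ and $b$ can replace $u$ in its class, and $(p-a)+(u-b)+(a+b-u)=p$.
\end{proof}

\subsection{Sinks}

A measurable set is \textbf{closed} if the set of arcs leaving it is null. For a measurable set $Y$, let $Y^+=\{u:\inn_Y(u)>0\}$ and $\cl(Y)=Y\cup Y^+\cup Y^{++}\cup\cdots$. Up to a null set, $\cl(Y)$ is the smallest closed set containing $Y$. If $Y$ is spread, then so is $\cl(Y)$, and
\begin{equation}\label{eq:closure}
p\To y\text{ for all }y\in Y\qquad\text{implies}\qquad p\To u\text{ for all }u\in\cl(Y).
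\end{equation}
Indeed, for $u\in Y^+$ we may use $(p-y)+(y-u)$, where $y\in A(u)\cap Y$ has a fresh color.

A \textbf{sink} is a non-null closed set on which $\out_V\ge1$ almost everywhere, and which is minimal with these properties up to null sets. Sinks do not depend on the state. Every non-null closed set on which $\out_V\ge1$ almost everywhere has measure at least $1$, and countable intersections of closed sets are closed. By exhaustion, every such set contains a sink. Distinct sinks are disjoint up to null sets, so there are at most $M$ of them.

If $P$ is a sink, then $P^+=P$ up to a null set, so $P$ is spread. Say that $p$ \textbf{feeds} a set $X$ if $p\To u$ whenever $\inn_X(u)>0$. Applying \eqref{eq:closure} to $B(p)\cap P$, we see that every vertex $p$ with $\out_P(p)>0$ feeds $P$.

Lemma~\ref{lemma:merge} says nothing about two vertices of the same color. We chose $\phi_0$ so that such pairs would be negligible:

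\begin{lemma}[Cliques in sinks]\label{lemma:clique}
Let $X$ be a measurable subset of the union of the sinks, and let $Y\supseteq X$ be measurable. Suppose that any two differently colored vertices of $Y$ are adjacent. Then almost every vertex of $X$ is the only vertex of its color in $Y$. Consequently:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is a clique up to a null set, so $\mu(X)\le1$;
\item if $\mu(X)=1$ and $Y$ is spread, then $Y\setminus X$ is null.
\end{enumerate}
\end{lemma}
\begin{proof}
First we show that almost no vertex of a sink $P$ lies in a monochromatic edge of $T$. Since sinks are spread, it is enough to do so for $\phi_0$. Suppose that such vertices form a non-null set $Z$. Almost every $u\in P$ belongs to $\cl(B(u))$. Hence, for some $j$, there is a non-null set of closed walks $u_1\to\cdots\to u_j\to u_1$ with $u_1\in Z$.

Almost every arc ends in a finite class, and $T$ has $o(W^2)$ edges. So in almost all of these walks the colors are distinct and no $u_i$ has a $T$-neighbor in the class of $u_{i+1}$, with indices taken modulo $j$. Giving each $u_i$ the color of $u_{i+1}$ then decreases the number of monochromatic edges of $T$, a contradiction.

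Now suppose that a non-null set of vertices of $X$ share their colors with other vertices of $Y$. Order each class internally. For some finite $i\ne j$, there is a non-null internal set of colors whose $i$th vertex lies in $X$ and in no monochromatic edge of $T$, and whose $j$th vertex lies in $Y$. These pairs form a skew matching that avoids $T$ and is not of size $o(W)$, which is impossible.

Part (a) follows. For (b), a non-null subset of $Y\setminus X$ with distinct colors would extend the clique from (a) to one of measure greater than $1$.
\end{proof}

We will often use (a) in the following form: \emph{a subset of the union of the sinks with measure greater than $1$ contains two nonadjacent vertices with fresh colors.}

\subsection{Blocks and maximal states}

\begin{defn}[Slack and tight sinks]
Fix a state. A sink $P$ is \textbf{slack} if for every finite set $F$ of colors there is a move with effect $a$, where $\inn_P(a)>0$ and the palette, $\{\phi(a)\}$, and $F$ are pairwise disjoint. Otherwise $P$ is \textbf{tight}. We say that $P$ \textbf{leads to} a sink $P'$ if the same condition holds with effect $a-b$ in place of $a$, where $\out_{P'}(b)>0$.
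\end{defn}

Suppose that $p$ feeds $P$. If $P$ is slack, then $p$ is not stuck, and if $P$ leads to $P'$, then $p$ feeds $P'$. Conversely, almost every vertex of a tight sink is stuck, and if almost every vertex of $P$ feeds $P'$, then $P$ leads to $P'$. So ``leads to'' is a preorder in which tight sinks lead only to tight sinks.

A \textbf{block} is the union of an equivalence class of tight sinks. A block $\Pi'\ne\Pi$ is \textbf{below} $\Pi$ if the sinks of $\Pi$ lead to those of $\Pi'$. Every vertex $p$ with $\out_\Pi(p)>0$ feeds $\Pi$.

\begin{lemma}[Tight sinks]\label{lemma:tight}
Let $P$ be a tight sink.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For almost every $x\in P$, the set $A(x)\cap P$ is a clique up to a null set, and
\[
\inn_P(x)=\out_P(x)=\out_V(x)=1,\qquad |N(x)|=\Delta-o(W),\qquad \sum_c e_+(x,c)=o(W).
\]
\item Every non-null measurable subset of $P$ contains a non-null clique.
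\item The set $\{z:d_P(z)>0\}$ is spread.
\item If $z$ is stuck and $\out_P(z)>0$, then $d_P(z)\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma:merge} with a stuck vertex that feeds $P$. By Lemma~\ref{lemma:clique}, for almost every $x\in P$ the set $A(x)\cap P$ is a clique up to a null set, so $\inn_P(x)\le1$. Since $\out_P=\out_V\ge1$ almost everywhere on $P$, Fubini's theorem forces equality in both bounds. The rest of (a) follows from \eqref{eq:sum}.

A non-null subset of $P$ has non-null intersection with one of these cliques, which gives (b). By (a), a set of $\eta W$ colors covers at most $2\eta W+o(W)$ neighbors of almost every $x\in P$, which gives (c).

For (d), take $u\in B(z)\cap P$ as in (a), with color outside a barrier for $z$. Then $z$ is adjacent to almost every $b\in A(u)\cap P$, since otherwise $(z+b-u)+(u-b)=z$ for a suitable $b$.
\end{proof}

Once a state is fixed, we remove null sets from the tight sinks so that they are disjoint and all their vertices are colored, are stuck, and satisfy Lemma~\ref{lemma:tight}(a).

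The \textbf{profile} of a state is the set of true statements of the form ``$P$ is slack'' or ``$P$ leads to $P'$.'' There are finitely many possible profiles. Fix one that is maximal under inclusion among the profiles of states, and call the states with this profile \textbf{maximal}. All maximal states have the same blocks.

\begin{lemma}[Persistence]\label{lemma:persist}
Let $\phi$ be maximal and let $C_1,C_2,\ldots$ be pairwise disjoint finite sets of colors. Then there are an infinite set $J$ of indices and a countable set $C$ of colors, disjoint from $\bigcup_{i\in J}C_i$, with the following property. Every state that has the same class as $\phi$ for all but finitely many $c\in C$ is maximal.
\end{lemma}
\begin{proof}
Each statement in the profile is witnessed by an infinite sequence of moves whose color sets, consisting of the palette and $\phi(a)$, are pairwise disjoint. Thin these finitely many sequences and the sequence $(C_i)$ so that they remain infinite and all the sets are disjoint. Let $C$ be the union of the color sets of the remaining witnesses. A witness is valid in every state with the same classes on its color set. So each state in question has all the statements in the profile of $\phi$, and by maximality no others.
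\end{proof}

In particular, a state that differs from a maximal one in finitely many classes is maximal.

\section{Counting the arcs of a block}\label{sec:count}

In this section we fix a state, a block $\Pi$, a stuck vertex $p$ that feeds $\Pi$, and a barrier $F$ for $p$. We abbreviate $\inn_\Pi$ to $\inn$ and put $s(c)=\mu\{x\in\Pi:e(x,c)>0\}$.

\subsection{Two exchange lemmas}

\begin{lemma}[Vertices of one color]\label{lemma:twins}
Suppose that $u$ feeds $\Pi$ and that $X\subseteq A(u)\cap I_c$ is finite, where $c,\phi(u)\notin F$. Then $\sum_{x\in X}\inn(x)\le1$. If also $u\in\Pi$, $|X|\ge2$, and each vertex of $X$ is adjacent to almost all of $A(u)\cap\Pi$, then $\sum_{x\in X}\inn(x)\le s(c)$.
\end{lemma}
\begin{proof}
We may assume that $X$ is nonempty. Let $Y$ consist of the vertices $y\in\Pi\setminus I_c$ with $c\in L(y)$ whose $c$-blockers all lie in $X$. If $\mu(Y)>1$, choose nonadjacent $a,b\in Y$ with fresh colors. Replace $u$ by $X$ in its class, and replace $X$ by $a,b$ in $I_c$. This has effect $a+b-u$, and adding $(p-a)+(u-b)$ gives $p$. Hence $\mu(Y)\le1$.

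The disjoint sets $A(x)\cap\Pi$, $x\in X$, lie in $Y$, which proves the first bound. Under the additional hypotheses, almost every $y\in A(u)\cap\Pi$ with $e(y,c)\le0$ lies in $Y$ but in none of these sets. Such vertices have measure at least $1-s(c)$.
\end{proof}

\begin{lemma}[Merging after one more step]\label{lemma:step}
Let $F'\supseteq F$ be a barrier for a vertex $p'$. Suppose that $p'\To a\To w\to u\in\Pi$, that $a$ is adjacent to $w$, and that $a$, $w$, $u$ have distinct colors outside $F'$. Let $y\in A(u)\setminus\{w\}$ satisfy $\inn(y)>0$ and $\phi(y)\notin F'$. Then $w$ is adjacent to $y$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\phi(y)\notin\{\phi(a),\phi(w)\}$;
\item $\phi(y)=\phi(a)$, $p'$ feeds $\Pi$, and $\inn(a)+\inn(y)>1$;
\item $\phi(y)=\phi(a)$ and $\inn_{\Pi'}(a)>0$, where $\Pi'$ is a block that is fed by $p'$ and has almost no edges to $\Pi$.
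\end{enumerate}
Moreover, if $\phi(y)=\phi(w)$, then $\inn(y)\le s(\phi(w))$.
\end{lemma}
\begin{proof}
Suppose that $w$ and $y$ are nonadjacent, so $y\ne a$. In case (a) we have
\[
(p'-a)+(u-y)+(a-w)+(w+y-u)=p'.
\]
In cases (b) and (c) there are nonadjacent $b,b'\in A(a)\cup A(y)$ with fresh colors such that $p'\To b$ and $u\To b'$. Replace the first two summands by $(p'-b)+(u-b')+(b+b'-a-y)$.

Finally, $w$ is adjacent to almost all of $A(u)\cap\Pi$ by (a), and so is $y$ by Lemma~\ref{lemma:merge}. The last assertion is therefore Lemma~\ref{lemma:twins} with $X=\{w,y\}$.
\end{proof}

\subsection{The main inequality}\label{sec:ineq}

Let $\gamma=1/(100M)$, let $\Pi_0$ be an internal set equal to $\Pi$ up to a null set, and let
\[
Q=\{u:\phi(u)\notin F\text{ and }|A(u)\cap\Pi_0|\ge\gamma W\}.
\]
Then $Q$ is internal and equals $\Pi$ up to a null set. Each set $Q_c=Q\cap I_c$ has at most $M/\gamma$ elements.

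A vertex is \textbf{returning} if it has at least $0.9W$ out-neighbors in $Q$ and at most $\gamma^2W$ outside $Q$. A color $c\notin F$ is \textbf{regular} if
\begin{itemize}
\item fewer than $W/2$ vertices $x\in Q$ have $e(x,c)>0$; and
\item $|A(u)\cap\Pi_0|>0.6W$ for all $u\in Q_c$.
\end{itemize}
The other colors outside $F$ are \textbf{irregular}, and we let $\iota$ be their number. Let $Q^*$ be the set of vertices of $Q$ with regular colors. By Lemma~\ref{lemma:tight}, $\iota=o(W)$, so $Q\setminus Q^*$ is null.

Fix a hole $v$. No vertex $x\in Q$ has a free color outside $F$, since $p\To x$. So by \eqref{eq:sum}, the number of colors $c\notin F$ with $e(x,c)=-1$ equals
\begin{equation}\label{eq:t}
W-2|F|+\mathbf 1_{x\in N(v)}+t(x),\qquad\text{where}\quad t(x)\ge\sum_c e_+(x,c).
\end{equation}
For $u\in Q$, let $\ell(u)$ be the number of colors on $(A(u)\cap Q)\cup\{u\}$. Define
\[
S=\sum_{x\in Q^*}t(x)\qquad\text{and}\qquad D=\sum_{u\in Q^*}(W-\ell(u)).
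\]

\begin{prop}\label{prop:count}
Suppose that every vertex of $Q$ is returning, and that all but $o(W)$ of the arcs $x\to h$ with $x\in Q$ and $\phi(h)\notin F$ have returning heads. Then $\ell(u)\le W$ for all $u\in Q$, and
\[
\frac S4+\frac D2+\frac{\iota W}{10}+|N(v)\cap Q|\,\le\,2|F||Q|+o(W).
\]
\end{prop}
\begin{proof}
Every $u\in Q$ feeds $\Pi$. By Lemma~\ref{lemma:merge}, differently colored vertices of $A(u)\cap Q$ are adjacent. Hence $\ell(u)\le W$, and $\inn(u)\le1$ by Lemma~\ref{lemma:clique}.

Regard the color $\phi(x)$ as a loop at $x$, so that \eqref{eq:t} counts arcs. For $x\in Q^*$, keep all these arcs. For $x\in Q\setminus Q^*$, keep exactly $W-2|F|$ of them, including the loop and at least $0.9W$ arcs into $Q$. Let $X_{u,c}$ be the set of vertices of $Q_c$ with a kept arc to $u$, and put
\[
R_c=\sum_{u\in Q}\max\{|X_{u,c}|-1,0\},\qquad D_c=\sum_{u\in Q_c}(W-\ell(u)),\qquad S_c=\sum_{x\in Q^*}e_+(x,c).
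\]
Then $\sum_cS_c\le S$, and $R_c=0$ for regular $c$ by Lemma~\ref{lemma:twins}. Let $E$ be the number of kept arcs that leave $Q$. Counting the kept arcs at their tails and at their heads gives
\begin{equation}\label{eq:double}
S+D+\sum_{c\text{ irregular}}(D_c-R_c)+|N(v)\cap Q^*|\,\le\,E+2|F||Q|.
\end{equation}

\begin{claim}\label{claim:irregular}
If $c$ is irregular, then $D_c-R_c+S_c/2\ge W/5$.
\end{claim}
\begin{proof}
The set $Q_c$ is finite, each $x\in Q_c$ keeps at most $W$ arcs, and $\ell(x)\le(\inn(x)+o(1))W$. Therefore
\[
\frac{D_c}W+o(1)\,\ge\,\sum_{x\in Q_c}(1-\inn(x))\,\ge\,\int_\Pi\sum_{x\in X_{u,c}}(1-\inn(x))\,d\mu(u).
\]
Subtracting $R_c/W$, we obtain
\[
\frac{D_c-R_c}W+o(1)\,\ge\,\int_{\{u\in\Pi\,:\,X_{u,c}\ne\varnothing\}}\Bigl(1-\sum_{x\in X_{u,c}}\inn(x)\Bigr)\,d\mu(u).
\]
By Lemma~\ref{lemma:twins} the integrand is nonnegative. If the first condition for regularity fails, then $S_c\ge W/2-o(W)$ and we are done. Otherwise $s(c)\le1/2$ and some $x\in Q_c$ has $\inn(x)\le0.6$. The vertices $u$ with $x\in X_{u,c}$ have measure at least $0.9$. On them the integrand is at least $0.4$ if $|X_{u,c}|=1$, and at least $1-s(c)\ge1/2$ otherwise.
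\end{proof}

\begin{claim}\label{claim:thin}
We have $E\le S/4+D/2+\iota W/10+o(W)$.
\end{claim}
\begin{proof}
It suffices to count the kept arcs that leave $Q$ and have returning heads. Each such head $h$ receives at most $2\gamma W$ arcs from $Q$. Also $d_\Pi(h)\ge1$ by Lemma~\ref{lemma:step}(a), so $h$ has at least $0.9W$ neighbors in $Q^*$. Thus $I_c$ contains at most $(S_c+2MW)/(0.9W)$ of these heads, and at most $3\gamma(S_c+2MW)$ of our arcs end in $I_c$. At most $(M/\gamma)\gamma^2W=\gamma MW$ of them start in $I_c$.

Discard the arcs that end in a class with $S_c>MW$. There are at most $9\gamma S$ of them. Each color now appears on at most $10\gamma MW=W/10$ arcs. Next discard the at most $\iota W/10$ arcs on which an irregular color appears.

Let $E'$ be the number of remaining arcs. Since $\Pi$ is closed, $E'=o(W^2)$. Greedily choose an internal family of $m=\lceil5E'/W\rceil=o(W)$ remaining arcs $x_i\to h_i$ whose $2m$ colors are distinct.

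Let $u\in\Pi\cap Q^*$ have none of these colors. Any two heads $h_i,h_j\in A(u)$ are adjacent, as otherwise
\[
(p-x_i)+(x_i-h_i)+(u-x_j)+(x_j-h_j)+(h_i+h_j-u)=p.
\]
Since the colors of $x_i$ and $h_i$ are regular, Lemma~\ref{lemma:step} shows that each $h_i\in A(u)$ is adjacent to every vertex of $A(u)\cap Q$. So at most $W-\ell(u)$ of the chosen heads lie in $A(u)$. Each $h_i$ has out-neighbors $u$ of this kind of measure at least $0.9$. Hence $D\ge0.8mW\ge4E'$, and the claim follows.
\end{proof}

Substituting the two claims into \eqref{eq:double} proves the proposition.
\end{proof}

\section{Every block is sealed}\label{sec:sealed}

From now on we work with maximal states. A sequence of pairs or arcs is \textbf{color-disjoint} if no color appears on two of its members.

\begin{defn}[Sealed blocks]
A block $\Pi$ is \textbf{sealed} if the following hold in every maximal state.
\begin{enumerate}[label=\textup{(S\arabic*)}]
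\item\label{S1} For almost every pair $(x,c)$ with $x\in\Pi$, if some $c$-blocker of $x$ lies in a block, then all $c$-blockers of $x$ lie in $\Pi$.
\item\label{S2} For every real $\eta>0$, there is a finite set $F$ of colors with the following property. If $x$ feeds $\Pi$, $\inn_\Pi(x)>0$, $x\to h$, and $\phi(x),\phi(h)\notin F$, then $h$ is stuck and $\out_{V\setminus\Pi}(h)<\eta$.
\end{enumerate}
\end{defn}

By \ref{S1}, almost no edges join a sealed block to another block.

\subsection{Properties of sealed blocks}

Let $\Pi$ be sealed and fix a maximal state. Take $p\in\Pi$ and a barrier $F$ for $p$ that is large enough for \ref{S2} with $\eta=\gamma^2/2$. Define $Q$ as in \S\ref{sec:ineq}. Every vertex of $Q$ receives an arc from a vertex of $\Pi$ with a fresh color, so it is returning by \ref{S2}. It therefore feeds $\Pi$, and a second use of \ref{S2} verifies the remaining hypothesis of Proposition~\ref{prop:count}. We conclude that $S,D=O(W)$ and that $\iota$ is finite.

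We call $Q^*$ the \textbf{core} of $\Pi$, and for $u\in Q^*$ we put $K_u=(A(u)\cap Q^*)\cup\{u\}$. The core equals $\Pi$ up to a null set and has the following properties.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} Every $u\in Q^*$ feeds $\Pi$ and satisfies $\inn_\Pi(u)\ge0.6$ and $s(\phi(u))\le1/2$.
\item\label{C2} Each $K_u$ is a clique, and $\sum_{u\in Q^*}(W-|K_u|)=O(W)$. Hence $W-|K_u|$ is finite for almost all $u$. Also, for each real $\eta>0$, all but finitely many $u\in Q^*$ have $\inn_\Pi(u)>1-\eta$.
\item\label{C3} The integral $\int_\Pi e_+(x,c)\,d\mu(x)$ is finite for every color $c$. For each real $\eta>0$, it is less than $\eta$ for all but finitely many $c$.
\item\label{C4} All but finitely many $x\in Q^*$ have $\out_V(x)<2$.
\end{enumerate}
Here \ref{C2} uses Lemmas~\ref{lemma:merge} and \ref{lemma:twins}, the bound on $D$, and the fact that $Q\setminus Q^*$ is finite. Properties \ref{C3} and \ref{C4} come from the bound on $S$.

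The next two lemmas compare different maximal states.

\begin{lemma}[Extending the cliques]\label{lemma:Ramsey}
For almost every $u\in\Pi$ and every finite set $F'$ of colors, only finitely many vertices of $A(u)\setminus Q^*$ are adjacent to all the vertices of $K_u$ with colors outside $F'$.
\end{lemma}
\begin{proof}
Take $u\in\Pi\cap Q^*$ with $W-|K_u|$ finite, and suppose that there are infinitely many such vertices. The cliques among them have bounded size, so by Ramsey's theorem they include an infinite independent set $\{y_1,y_2,\ldots\}$. Each $y_i$ has $d_\Pi(y_i)\ge1$. By \ref{C3}, no class contains infinitely many of them, so we may assume that they have distinct colors.

Apply Lemma~\ref{lemma:persist} with $C_i=\{\phi(y_i)\}$ to obtain $J$ and $C$. After uncoloring $u$, we can give its color to any finitely many of the $y_i$. By saturation, there is a state with at most one additional hole in which all $y_i$, $i\in J$, have this color and the classes of the colors in $C\setminus\{\phi(u)\}$ are unchanged. This state is maximal but violates \ref{C3}.
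\end{proof}

\begin{lemma}[Creating new arcs]\label{lemma:new}
Suppose that for each $i\ge1$ we have a move with effect $0$ after which $x_i\to w_i$ is an arc. Suppose also that $x_i\in\Pi$, that $\phi(x_i)$ is not in the palette, and that $w_i$ keeps its color. If the sets $C_i$ consisting of the palette, $\phi(x_i)$, and $\phi(w_i)$ are pairwise disjoint, then $\liminf_i\out_\Pi(w_i)\ge1$.
\end{lemma}
\begin{proof}
Otherwise we may assume that $\out_\Pi(w_i)\le1-\eta$ for all $i$ and some $\eta>0$. Take $J$ and $C$ from Lemma~\ref{lemma:persist}. Any finitely many of the moves can be performed together. By saturation, some state agrees with $\phi$ on $C$ and, for each $i\in J$, with the result of the $i$th move on $C_i$. This state is maximal, and in it the arcs $x_i\to w_i$, $i\in J$, violate \ref{S2}.
\end{proof}

We now rule out two ways of entering $\Pi$.

\begin{lemma}[Sequences of entering vertices]\label{lemma:sequence}
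Let $(a_i,w_i)$ be a color-disjoint infinite sequence of adjacent colored pairs with $a_i\To w_i\notin Q^*$. Suppose that either all $a_i$ lie in $Q^*$, or there is a block $\Pi'\ne\Pi$ with $\inn_{\Pi'}(a_i)>0$ for all $i$. Then almost every $u\in\Pi$ lies in only finitely many of the sets $B(w_i)$.
\end{lemma}
\begin{proof}
Take $p'\in\Pi$ in the first case and $p'\in\Pi'$ in the second, and let $F'\supseteq F$ be a barrier for $p'$. Let $u$ be as in Lemma~\ref{lemma:Ramsey}, with $\phi(u)\notin F'$. By Lemma~\ref{lemma:step}, \ref{C1}, and \ref{S1}, all but finitely many $w_i\in A(u)$ are adjacent to all the vertices of $K_u$ with colors outside $F'$. Now apply Lemma~\ref{lemma:Ramsey}.
\end{proof}

\begin{lemma}[Almost no vertex enters]\label{lemma:enter}
The set $Z=\{z\notin\Pi:\out_\Pi(z)>0\text{ and }d_\Pi(z)>0\}$ is null. In particular, by Lemma~\ref{lemma:tight}\textup{(d)}, the stuck vertices $z\notin\Pi$ with $\out_\Pi(z)>0$ form a null set.
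\end{lemma}
\begin{proof}
Suppose that $Z$ is non-null. By Lemma~\ref{lemma:tight}(c) it is spread, so we may ignore any null set of colors. We first observe that, for each finite set $F'$ of colors,
\begin{equation}\label{eq:nonnbr}
\begin{gathered}
\text{for almost every arc $z\to u$ from $Z$ to $\Pi$, some vertex $y\in K_u$}\\
\text{with $\phi(y)\notin F'\cup\{\phi(z)\}$ is not adjacent to $z$.}
\end{gathered}
\end{equation}
This is clear unless $z$ is adjacent to almost all of $K_u$. In that case Lemma~\ref{lemma:twins} and \ref{C1} show that $K_u$ has no vertex of color $\phi(z)$, and Lemma~\ref{lemma:Ramsey} applies.

Call two vertices $z,z'\in I_c$ \textbf{partners} if the set $X(z,z')$ of vertices $x\in\Pi$ with $c\in L(x)$ whose $c$-blockers are exactly $z$ and $z'$ is non-null. Almost every $z\in Z$ has a partner. Indeed, its class is finite, almost all of its neighbors $x\in\Pi$ have $e(x,\phi(z))\le0$, and almost none of them has an arc to $z$. By \ref{S1}, almost every $z\in Z$ has all its partners outside $\Pi$.

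If $z$, $u$, $y$ are as in \eqref{eq:nonnbr}, delete $z$ from its class and add the moves $(z+y-u)+(u-y)$. The total effect is $0$, and afterwards almost every vertex of $X(z,z')$ has an arc to $z'$. It follows that, for almost every $z\in Z$, every partner $z'$ has $\out_\Pi(z')\ge1$. Otherwise, for some $\eta>0$, we could choose such moves one after another with fresh colors and with $\out_\Pi(z')\le1-\eta$, contradicting Lemma~\ref{lemma:new}. In particular $z'\in Z$, so by symmetry $\out_\Pi(z)\ge1$ for almost every $z\in Z$.

Let $F'\supseteq F$ be a finite set containing the colors of the exceptions in \ref{C4}. Choose partners $z,z'\in Z$ with color outside $F'$ such that $\out_\Pi(z),\out_\Pi(z')\ge1$ and \eqref{eq:nonnbr} holds for almost all of their arcs into $\Pi$. This gives non-neighbors $y(u)$ of $z$ for almost all $u\in B(z)\cap\Pi$, and non-neighbors $y'(u')$ of $z'$ for almost all $u'\in B(z')\cap\Pi$. We will find a move with effect $z+z'$ that avoids $F'\cup\{\phi(z)\}$.

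\smallskip
\textbf{Case 1:} There is a vertex $y$ with $y(u)=y=y'(u')$ for all but finitely many $u$ and $u'$.
\smallskip

Since $\out_V(y)<2$, the vertices $z$, $z'$, $y$ have a common out-neighbor $u\in\Pi$ with a fresh color. They are pairwise nonadjacent, so we can use $(z+z'+y-u)+(u-y)$.

\smallskip
\textbf{Case 2:} There is no such vertex.
\smallskip

Then the two functions have disjoint ranges on suitable infinite subsets of their domains. The vertices in each domain have distinct colors. So we can choose $u$ and $u'$ such that $y=y(u)$ differs from $y'=y'(u')$, while $\phi(u)$ and $\phi(u')$ are distinct and lie outside $F'\cup\{\phi(z),\phi(y),\phi(y')\}$. If $\phi(y)\ne\phi(y')$, use
\[
(z+y-u)+(z'+y'-u')+(u-y)+(u'-y').
\]
If $\phi(y)=\phi(y')$, then $(A(y)\cup A(y'))\cap\Pi$ has measure at least $1.2$. It contains nonadjacent vertices $b,b'$ with fresh colors, and we replace the last two summands by $(u-b)+(u'-b')+(b+b'-y-y')$.

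\smallskip

In either case, add $(p-x)+(x-z-z')$ for some $x\in X(z,z')$ with a fresh color. The result avoids $F$ and has effect $p$, a contradiction.
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop:sealed}
Every block is sealed.
\end{prop}
\begin{proof}
There are finitely many blocks, so we may assume that all blocks below $\Pi$ are sealed. Fix a maximal state and a vertex $p\in\Pi$. Write $\Pi\To y$ if $q\To y$ for every $q$ that feeds $\Pi$.

\begin{claim}\label{claim:below}
If $Y$ is spread and $\Pi\To y$ for all $y\in Y$, then almost all of $Y$ lies in $\Pi$ and the blocks below it.
\end{claim}
\begin{proof}
By \eqref{eq:closure}, we may assume that $Y$ is closed. Almost all its vertices are stuck, and every sink contained in $Y$ belongs to $\Pi$ or to a block below it. Let $Y'$ be the part of $Y$ outside these blocks. By Lemma~\ref{lemma:enter}, almost no arcs go from $Y'$ to the blocks below $\Pi$.

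Let $u\in\Pi$ have its color outside a barrier for $p$. By Lemma~\ref{lemma:merge}, differently colored vertices of $A(u)\cap(\Pi\cup Y')$ are adjacent, apart from finitely many colors. So $A(u)\cap Y'$ is null by Lemma~\ref{lemma:clique}(b). Thus $Y'$ is closed. Since it contains no sink, it is null.
\end{proof}

\emph{Proof of \ref{S1}.} By Lemma~\ref{lemma:tight} and since $\Pi$ is closed, we only need to consider pairs $(x,c)$ with $c\in L(x)$ and exactly two blockers. Let $Y$ be the set of vertices $w\notin\Pi$ whose class $I_c$ is finite and contains a vertex $u$ of some tight sink $P$ such that the set
\[
X=\{x\in\Pi:c\in L(x)\text{ and }N(x)\cap I_c=\{u,w\}\}
\]
is non-null, where $u\ne w$.

The set $X$ contains a non-null clique, and $A(u)\cap P$ contains a clique of measure $1$ disjoint from it. So there are nonadjacent $x\in X$ and $y\in A(u)\cap P$ with fresh colors. For $q$ feeding $\Pi$, the move $(q-x)+(u-y)+(x+y-u-w)$ shows that $q\To w$. By Claim~\ref{claim:below}, almost all of $Y$ lies in the blocks below $\Pi$. These have almost no edges to $\Pi$, so $Y$ is null.

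Thus, almost always, if one of the two blockers lies in a block, then the other lies in $\Pi$. Applying this twice gives \ref{S1}.

\smallskip

\emph{Proof of \ref{S2}.} The head of an arc as in \ref{S2} is stuck as soon as both colors avoid a barrier for $p$. So if \ref{S2} fails, there is a color-disjoint infinite sequence of arcs $x_i\to h_i$ such that $x_i$ feeds $\Pi$, $\inn_\Pi(x_i)>0$, and $\out_{V\setminus\Pi}(h_i)\ge\eta$.

Let $Y$ be the set of vertices outside $\Pi$ that lie in infinitely many $B(h_i)$. It is spread, it has measure at least $\eta$, and $\Pi\To y$ for all $y\in Y$. By Claim~\ref{claim:below}, $Y$ has non-null intersection with some block $\Pi_1$ below $\Pi$. Let $Q_1$ be the core of $\Pi_1$. By Lemma~\ref{lemma:sequence}, infinitely many $h_i$ lie in $Q_1$, and we may assume that they all do. Below we freely discard finitely many indices.

By Lemma~\ref{lemma:merge}, $x_i$ is adjacent to almost all of $A(h_i)\cap\Pi_1$, so $d_{\Pi_1}(x_i)\ge0.6$. Let $c_i=\phi(x_i)$ and
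\[
U_i=\{b\in N(x_i)\cap\Pi_1\cap Q_1:e(b,c_i)\le0\text{ and }d_\Pi(b)=0\}.
\]
By \ref{C3} and \ref{S1} for $\Pi_1$, we have $\mu(U_i)\ge1/2$. Each $b\in U_i$ has $c_i$ in its list and has at most one $c_i$-blocker other than $x_i$.

For $y\in A(x_i)\cap\Pi$ with a fresh color, the move $(y-x_i)+(x_i-y)$ has effect $0$ and replaces $x_i$ by $y$ in its class. Call this \emph{clearing} $x_i$. We can choose $y$ nonadjacent to any finitely many vertices with $d_\Pi=0$, and the palette can avoid any finitely many colors other than $c_i$.

If some $b\in U_i$ with a fresh color has no second blocker, then clearing $x_i$ and adding $b$ to the class gives a move with effect $b$. The sinks of $\Pi_1$ are tight, so for all large $i$ almost every $b\in U_i$ has a second blocker.

Suppose that, for infinitely many $i$, the second blocker lies in $Q_1$ for almost all $b\in U_i$. A class contains at most $2M$ vertices of $Q_1$, so a single $w\in Q_1$ is the second blocker on a set of measure at least $1/(4M)$. By \ref{C2}, for large $i$ this set and $A(w)\cap\Pi_1$ have total measure greater than $1$. Their union contains nonadjacent $b,b'$ with fresh colors and $d_\Pi(b)=d_\Pi(b')=0$. Clear $x_i$, replace $w$ by $b,b'$, and add the move $w-b'$. The effect is $b$, which again contradicts tightness.

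We can therefore choose $b_i\in U_i$ with fresh colors whose second blockers $w_i$ lie outside $Q_1$. Pass to a subsequence on which the pairs $(b_i,w_i)$ are color-disjoint. Clearing $x_i$ creates the arc $b_i\to w_i$, so $b_i\To w_i$. By Lemma~\ref{lemma:new}, infinitely many $i$ satisfy $\out_{\Pi_1}(w_i)\ge1/2$. Hence a non-null set of vertices of $\Pi_1$ lie in infinitely many $B(w_i)$. This contradicts Lemma~\ref{lemma:sequence}.
\end{proof}

\section{Graphs with large cliques}\label{sec:large}

\begin{theoagain}
For every integer $M\ge1$, there is $W_0$ such that if $W\ge W_0$ is an integer and $G$ is a graph with at most $MW$ vertices and $\omega(G)\le W$, then $\chi_\ell(G)\le\lceil(\Delta(G)+1+W)/2\rceil$.
\end{theoagain}

We continue with the limit graph. Let $d$ be the standard part of $\Delta/W$, so that $d_V(z)\le d$ for every vertex $z$. The next lemma applies to \emph{every} stuck vertex, with no exceptional set.

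\begin{lemma}\label{lemma:home}
In a maximal state, every stuck vertex $z$ has a block $\Pi$, called its \textbf{home}, such that $d_\Pi(z)=d$ and $\out_{V\setminus\Pi}(z)=0$.
\end{lemma}
\begin{proof}
Almost all vertices of $\cl(B(z))$ are stuck, and all sinks in this set are tight. By Proposition~\ref{prop:sealed} and Lemma~\ref{lemma:enter}, its part outside the blocks is closed, and hence null. So $\out_\Pi(z)>0$ for some block $\Pi$. This holds for every stuck vertex, so Lemma~\ref{lemma:enter} shows that almost no vertex outside the blocks is stuck.

A stuck vertex $x$ has only finitely many colors $c\in L(x)$ with exactly two blockers $y,y'$, neither of which is stuck, because $(x-y-y')+y+y'=x$. Combining this with \ref{S1} and Lemma~\ref{lemma:tight}(a), we see that for almost every pair $(x,c)$ with $x\in\Pi$, all $c$-blockers of $x$ lie in $\Pi$. Hence $d_\Pi=d$ almost everywhere on $\Pi$.

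Suppose that $d_\Pi(z)<d$. Choose $u\in B(z)\cap\Pi$ whose color $c$ avoids a barrier for $z$ and the null sets above. Then $U=I_c\cap\Pi$ is finite, $d_\Pi(u)=d$, and $\int_\Pi e(x,c)\,d\mu(x)=-|U|$. Replacing $u$ by $z$ in $I_c$ makes this integral smaller than $-|U|$. So one of the following holds for the new class.
\begin{itemize}
\item The color $c$ is free on a non-null subset of $\Pi$. Then $(z-u+b)+(u-b)=z$ for a suitable $b$.
\item Some $t\in(U\setminus\{u\})\cup\{z\}$ has in-neighbors in $\Pi$ of measure greater than $1$. Two of them, $b$ and $b'$, are nonadjacent and have fresh colors. Then $(z-u-t+b+b')+(u-b)+(t-b')=z$.
\end{itemize}
Both are impossible. Thus $d_\Pi(z)=d$, and almost all neighbors of $z$ lie in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:list}]
Choose a maximal state with the fewest holes. Since $G$ has no internal $L$-coloring, there is a hole $v$. No move has effect $v$, as the result would be a maximal state with fewer holes. So the empty set is a barrier for $v$. Let $\Pi$ be the home of $v$. We check the hypotheses of Proposition~\ref{prop:count} with $p=v$ and $F=\varnothing$.

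Every $x\in Q$ is stuck, since $v\To x$. As $d_\Pi(x)>0$, its home is $\Pi$. So $x$ is returning, and in fact it has only $o(W)$ out-neighbors outside $Q$.

The head of any arc from $Q$ is stuck as well. If it is not returning, then its home is another block, and it has $o(W)$ neighbors in $Q$. By \ref{S2}, there are finitely many colors such that every arc from $Q$ with a non-returning head has one of them on its tail or its head. These colors appear on finitely many vertices of $Q$, each of which sends $o(W)$ such arcs. By \ref{C3}, they also appear on only finitely many vertices that have a home, and each non-returning head among these receives $o(W)$ arcs from $Q$. So there are $o(W)$ such arcs in total.

Proposition~\ref{prop:count} now gives $|N(v)\cap Q|=o(W)$. But $d_\Pi(v)\ge\out_\Pi(v)\ge1$, a contradiction.
\end{proof}

\section{Graphs without large cliques}\label{sec:small}

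\begin{propagain}
For every $\epsilon>0$, there are $\delta>0$ and $n_0$ such that Conjecture~\ref{conj:Reed} holds for all graphs with $n\ge n_0$ vertices, $\Delta\ge\epsilon n$, and $\omega\le\delta n$.
\end{propagain}

We return to finite graphs. If the proposition fails, there is a sequence of counterexamples $G$ with $n\to\infty$, $\Delta\ge\epsilon n$, and $\omega=o(n)$. Asymptotic notation now refers to this sequence, and we pass to subsequences freely. An induced subgraph $H$ of $G$ is \textbf{$\beta$-loose} if every set of at least $\Delta-\beta n$ of its vertices spans at least $\beta n^2$ non-edges. Here $n$ and $\Delta$ always refer to $G$.

\subsection{Loose subgraphs}

\begin{lemma}\label{lemma:weight}
Let $H$ be $\beta$-loose for a fixed $\beta>0$. Then there is $\eta>0$ such that the following holds for large $n$. If $p\colon V(H)\to[0,1]$ has total weight at least $(1-\eta)\Delta$, then $H$ has an independent set of size at most $1/\eta$ and weight at least $2+\eta$.
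\end{lemma}
\begin{proof}
Otherwise we may assume that $p$ has total weight at least $(1-o(1))\Delta$ and that, for some $K\to\infty$, all independent sets of size at most $K$ have weight at most $2+o(1)$.

Let $\rho\to0$ sufficiently slowly. Apply Szemer\'edi's regularity lemma \cite{KS} with a parameter much smaller than $\rho^{10/\rho}$, refining a partition on whose sets $p$ varies by at most $\rho$. After discarding $o(n)$ vertices, we have parts $V_1,\ldots,V_m$ of a common size $a\Delta$, where $m\to\infty$ and each part lies in $o(m)$ irregular pairs. By the choice of $\rho$, we may assume that $10/\rho\le K$ and $\omega=o(\rho^{10/\rho}a\Delta)$.

Give each index mass $a$, and let $p_i$ be the minimum of $p$ on $V_i$. Let $d_{ij}$ be the density of $(V_i,V_j)$ if this pair is regular,\ and put $d_{ij}=1$ if it is irregular or $i=j$. Then
\[
\sum_i ap_i\ge1-o(1)\qquad\text{and}\qquad\deg(j):=\sum_i ad_{ij}\le1+o(1).
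\]
Call a pair of indices \textbf{full} if $d_{ij}>1-\rho$, \textbf{low} if $d_{ij}\le1/2-\rho$, and \textbf{half} otherwise. An assignment of multiplicities $m_j\in\{0,1,2\}$ is \textbf{valid} if
\begin{itemize}
\item $m_j=0$ whenever $p_j<\rho$;
\item no two distinct indices of positive multiplicity form a full pair; and
\item any two distinct indices of multiplicity $2$ form a low pair.
\end{itemize}

Every valid assignment satisfies $\sum_jm_jp_j\le2+o(1)$. To see this, we may assume that at most $\lceil3/\rho\rceil$ multiplicities are positive. As in \cite{EHSS}, we find an independent set with $m_j$ vertices in each $V_j$. First choose the single vertices, each typical with respect to the current candidate sets. Then treat the parts of multiplicity $2$. A typical vertex of such a part is nonadjacent to more than a $(1+\rho)/2$ fraction of each remaining candidate set. The typical vertices do not form a clique, so two of them are nonadjacent, and their common non-neighbors make up at least a $\rho$ fraction of each of these sets.

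We build valid assignments greedily. For $p_i\ge\rho$ and $t\in\{1,2\}$, the \textbf{event} $(i,t)$ has value $tp_i$. Processing it sets $m_i=t$, provided that $m_i$ is still $0$ and the assignment stays valid. Process the events in order of decreasing value, allowing errors of $o(1)$ in the order. Then
\begin{equation}\label{eq:cover}
c_i:=\sum_jd_{ij}m_jp_j\,\ge\,2p_i-o(1).
\end{equation}
This is clear if $(i,2)$ is accepted or is rejected because of a full pair. If it is rejected because of a half pair, that pair contributes at least $p_i-o(1)$. Another $p_i-o(1)$ then comes either from accepting $(i,1)$ or from a full pair that rejects it.

This argument does not use the terms in which $ij$ is low, or in which $ij$ is half and $m_j=1$. Call these terms \textbf{wasted}. We have
\[
\sum_iac_i=\sum_jm_jp_j\deg(j)\le2+o(1).
\]
Hence the wasted terms contribute $o(1)$ to this sum, and
\begin{equation}\label{eq:equal}
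\sum_ia\,|c_i-2p_i|=o(1).
\end{equation}

Let $p^*=\max_ip_i\ge\epsilon-o(1)$. Call $j$ \textbf{top} if $p_j=p^*-o(1)$. We make three observations. They hold for any sequence of top indices, and hence uniformly over any set of indices that are uniformly top.

\smallskip

(i) \emph{If $j$ is top, then $\deg(j)=1-o(1)$, the low pairs contribute $o(1)$ to $\deg(j)$, and all but $o(1)$ mass of the indices that are half or full to $j$ are top.}

Process $(j,2)$ first. The first two assertions follow from the estimates above. For the third, use \eqref{eq:equal} and the fact that $c_i\ge p^*+p_i-o(1)$ whenever $ij$ is not low.

\smallskip

(ii) \emph{If $j,j'$ are top and $jj'$ is low, then the indices full to both have mass $o(1)$.}

Process $(j,2)$ and $(j',2)$ first. The indices in question have $c_i\ge4p^*-o(1)$.

\smallskip

(iii) \emph{If $j$ is top, then, for all but $o(1)$ mass of the top indices $j'$ half to $j$, the indices half to $j'$ have mass $o(1)$.}

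Process $(j,2)$ first, and then all events of value greater than $1.5p^*$. If $j'$ is full to an index accepted so far, then $c_{j'}\ge2.5p^*-o(1)$ in the completed assignment. So such $j'$ have mass $o(1)$. For any other $j'$, process $(j',1)$ at this point, so that it is accepted, and continue. Our proof of \eqref{eq:cover} can now fail only for indices $i$ that are full to $j'$ and have $2p_i\le1.5p^*$. These have mass $o(1)$ by (i). So the wasted terms still contribute $o(1)$, and they include $d_{ij'}p_{j'}$ for each $i$ half to $j'$.

\smallskip

By (i), there is a set $J_1$ of top indices of mass at least $1-o(1)$. There is also a set $J_2\supseteq J_1$ of top indices containing all but $o(1)$ mass of the indices that are half or full to any given $i\in J_1$. By (iii), the half pairs within $J_2$ have mass $o(1)$. Averaging and using (i) and (ii), we find $i\in J_1$ such that the indices of $J_2$ full to $i$ have mass at least $1-o(1)$, and all but $o(1)$ mass of the pairs among them are full. The corresponding parts contain at least $\Delta-o(n)$ vertices and span $o(n^2)$ non-edges, contradicting looseness.
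\end{proof}

\begin{lemma}\label{lemma:loose}
If $H$ is $\beta$-loose for a fixed $\beta>0$, then $\chi(H)\le\Delta/2-\Omega(n)$.
\end{lemma}
\begin{proof}
Take $\eta$ from Lemma~\ref{lemma:weight} and put $\lambda=n^{-1/2}$. We remove independent sets from $H$ one at a time. For $v\in V(H)$, let $r(v)$ be the number of neighbors of $v$ not yet removed. Put $\Phi=\sum_ve^{\lambda r(v)}$ and $y_v=e^{\lambda r(v)}/\Phi$.

Suppose that $\max r\ge(1-\eta/2)\Delta$. Let $p(u)=\sum_{v\in N_H(u)}y_v$ for each remaining vertex $u$, and $p(u)=0$ for the others. The total weight is
\[
\sum_vy_vr(v)\,\ge\,\max r-\lambda^{-1}\log n\,\ge\,(1-\eta)\Delta.
\]
Remove the set $I$ supplied by Lemma~\ref{lemma:weight}. This multiplies $\Phi$ by
\[
\sum_vy_ve^{-\lambda|N(v)\cap I|}\,\le\,1-\lambda(2+\eta)+\lambda^2/\eta^2\,\le\,e^{-\lambda(2+\eta/2)}.
\]
Initially $\Phi\le ne^{\lambda\Delta}$. So after at most $\eta\Delta/(4+\eta)+o(n)$ steps we have $\max r<(1-\eta/2)\Delta$. Theorem~\ref{theo:list}, with $M$ arbitrarily large and $W=\lceil n/M\rceil$, colors the remaining vertices with $\Delta/2-\eta\Delta/4+o(n)$ colors.
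\end{proof}

\subsection{Near-cliques}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $k=\lceil(\Delta+1+\omega)/2\rceil$. As long as possible, remove from $G$ a set of at least $\Delta-o(n)$ vertices that spans $o(n^2)$ non-edges. Each such set has size $\Delta+o(n)$. We obtain a partition $V(G)=C_1\cup\cdots\cup C_r\cup R$, where $r\le2/\epsilon$ and $G[R]$ is $\beta$-loose for some fixed $\beta>0$.

By the degree bound, $o(n^2)$ edges join different parts. So there is a set $X$ of $o(n)$ vertices such that each vertex outside $X$ has $o(n)$ neighbors outside its part, and each vertex of $C_i\setminus X$ has $\Delta-o(n)$ neighbors in $C_i$. Let $\eta=\epsilon/200$, and let $C_i^+$ be the set of all vertices with at least $(1-\eta)\Delta$ neighbors in $C_i$. These sets are disjoint, and $C_i\setminus X\subseteq C_i^+\subseteq C_i\cup X$. Call the vertices of $X\setminus\bigcup_iC_i^+$ \textbf{hubs}.

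By Lemma~\ref{lemma:loose}, we can color $R\setminus X$ with $k-\Omega(n)$ colors. After splitting large classes, we may also assume that the classes have bounded size. Give each hub its own new color, and agree never to use a hub's color on another vertex of $X$. We now color the sets $C_i^+$ in turn, using each color at most three times on each of them.

Let $C=C_i^+$ be the next set, let $N=|C|$, and let $\overline H$ be the complement of $G[C]$. Then $\overline H$ has maximum degree at most $2\eta N$ and independence number at most $\omega$. Say that a color is \textbf{unavailable} at $x\in C$ if it appears on a neighbor of $x$ or is excluded by our agreement. At most $\eta\Delta+o(n)$ colors are unavailable at each vertex. A color that is not the color of a hub is unavailable at no more than $3r\eta\Delta+o(n)\le\Delta/10$ vertices. The color of a hub is unavailable only at its neighbors and at $o(n)$ other vertices.

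Call a hub \textbf{heavy} if it has at least $\Delta/10$ neighbors in $C$, and let $h=o(n)$ be the number of heavy hubs. The color of each heavy hub is available at $\eta\Delta-o(n)$ or more vertices of $C\setminus X$. Since $\omega=o(n)$, we can greedily give these $h$ colors to disjoint nonadjacent pairs in $C\setminus X$.

Among the remaining vertices, choose disjoint triangles of $\overline H$ until we have $\lfloor N/100\rfloor$ of them or no more exist. Let $\nu$ be their number, and let $\overline H_0$ be what is left of $\overline H$. A maximum matching of $\overline H_0$ misses some number $s\le\omega$ of vertices. The pairs, triangles, matching edges, and missed vertices partition $C$ into $(N+s-\nu)/2$ independent sets of $G$.

\begin{claim}
We have $(N+s-\nu)/2\le k$.
\end{claim}
\begin{proof}
This is clear if $\nu=\lfloor N/100\rfloor$, so assume that $\overline H_0$ is triangle-free. By the Tutte--Berge formula, there is a set $A$ such that $\overline H_0-A$ has $|A|+s$ odd components. In particular $|A|\le\omega$, so $U=V(\overline H_0)\setminus A$ has at least $0.96N$ vertices.

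A vertex of $C$ with $j$ heavy hubs as neighbors has degree at least $N-1-\Delta+j$ in $\overline H$. Each heavy hub has at least $0.06N$ neighbors in $U$. At most $2\eta N(2h+3\nu+|A|)$ edges of $\overline H$ join $U$ to $C\setminus U$. Hence some vertex $x\in U$ has degree at least
\[
N-1-\Delta+0.06h-3\eta(2h+3\nu+|A|)\,\ge\,N-1-\Delta-\nu-|A|
\]
in $\overline H[U]$. Its neighbors in $\overline H[U]$, together with one vertex from each odd component not containing $x$, are independent in $\overline H$. Therefore
\[
\omega\,\ge\,(N-1-\Delta-\nu-|A|)+(|A|+s-1),
\]
that is, $N+s-\nu\le\Delta+\omega+2$. Since $N+s-\nu$ is even, the claim follows.
\end{proof}

It remains to assign distinct colors to at most $k-h$ independent sets, using the $k-h\ge\Delta/2-o(n)$ colors that do not belong to heavy hubs. Each set has at most three vertices, so at most $3\eta\Delta+o(n)$ colors are unavailable for it. Each of these colors is unavailable for at most $\Delta/10+o(n)$ sets. The two bounds add up to less than $k-h$, so Hall's theorem gives the assignment.

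After treating all the sets $C_i^+$, we have a proper $k$-coloring of $G$. This contradiction proves Proposition~\ref{prop:small}, and with it Theorem~\ref{theo:main}.
\end{proof}

\end{document}
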